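\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\ra}{\rightarrow}
\newcommand{\Om}{\Omega}
\newcommand{\del}{\delta}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\ah}{a_{\rm hom}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\title[Maximum of Gradient Fields]{Convergence in Law of the Maximum of Two Dimensional Gradient Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Euclidean field theory, homogenization, extreme values}
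\subjclass{60G70, 82B20, 35R60, 60K35}

\begin{document}

\begin{abstract}
Consider the Ginzburg-Landau gradient field on a square of side $N$ in $\Z^2$, with zero boundary values and an even, uniformly convex $C^2$ potential. For potentials with Lipschitz second derivative, the maximum of the field is known to be asymptotic to a multiple of $\log N$ and to be tight about its mean. In this paper the $\log\log N$ correction is determined, and the centered maximum is shown to converge in law to a randomly shifted Gumbel variable. The full extremal process is also shown to converge. No modulus of continuity is assumed for the second derivative. The proof couples the field to a Gaussian free field so that the difference at each site is of order one. The coupling is controlled by a point-wise estimate on the difference between the Green's function of the linearized Langevin dynamics and its homogenized limit.
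\end{abstract}

\maketitle

\section{Introduction.}
Let $V:\R\ra\R$ be an even $C^2$ function such that
\be \label{A1}
\la\le V''(z)\le\La, \quad z\in\R,
\ee
for some constants $0<\la\le\La$. For an integer $N\ge2$ put $D_N=\{1,\dots,N-1\}^2$, and call any lattice translate $D$ of $D_N$ a square of side $N$. The gradient field, or Ginzburg-Landau field, on $D$ is the random function $\phi$ which vanishes off $D$ and has law
\be \label{B1}
\exp\Big[-\sum_e V(\na\phi(e))\Big]\prod_{x\in D}d\phi(x)\big/{\rm normalization}.
\ee
The sum is over the edges $e=(x,x+{\bf e}_i)$ of $\Z^2$ which meet $D$. We identify functions of edges with vector fields by setting $F(e)=F_i(x)$, and write
\be \label{C1}
\na_i\phi(x)=\phi(x+{\bf e}_i)-\phi(x), \qquad \na^*F(x)=\sum_{i=1}^2[F_i(x-{\bf e}_i)-F_i(x)].
\ee
Expectation is denoted by $\langle\cdot\rangle$, and the $L^p$ norm of a random variable by $\|\cdot\|_p$. Our concern is with the largest values of $\phi$ on $D_N$ as $N\ra\infty$.

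If $V(z)=\ah z^2/2$ for a constant $\ah>0$, then (\ref{B1}) is the discrete Gaussian free field, whose extreme values are well understood \cite{bdg,bz,bdz,bl1,bl2}. They are described by the quantities
\be \label{D1}
g=\frac{1}{2\pi\ah}, \qquad \ga=\frac{2}{\sqrt g}, \qquad m_N=2\sqrt g\log N-\frac34\sqrt g\log\log N,
\ee
and by a random measure $Z$ on $(0,1)^2$ with total mass $|Z|\in(0,\infty)$. The rescaled positions of the high peaks, together with their heights relative to $m_N$, converge to a process which given $Z$ is Poisson with intensity $Z(dx)e^{-\ga h}dh$. A change of $\ah$ only multiplies $Z$ by a constant.

When $V$ is not quadratic, the scaling limit of (\ref{B1}) is still a Gaussian free field \cite{ns,gos,mi}. That limit concerns averages of $\phi$ over macroscopic regions, and it does not determine the extreme values. Whether the Gaussian description of the maximum persists was left open in \cite{bw,wz,swz}. We show here that it does.

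\begin{theorem}
Let $V$ be even and $C^2$ and satisfy (\ref{A1}), and let $\phi$ have the law (\ref{B1}) with $D=D_N$. There are constants $\ah\in[\la,\La]$ and $c_V\in(0,\infty)$, depending only on $V$, such that in the notation (\ref{D1}),
\be \label{E1}
\lim_{N\ra\infty}P\Big(\max_{D_N}\phi\le m_N+t\Big)=\big\langle \ \exp\big[-c_V\ga^{-1}|Z|e^{-\ga t}\big] \ \big\rangle, \quad t\in\R.
\ee
\end{theorem}

Theorem 1.1 is a consequence of a limit theorem for all the high points of the field.

\begin{theorem}
With the assumptions of Theorem 1.1, there is convergence in law
\be \label{F1}
\sum_{x\in D_N}\del_{(x/N,\,\phi(x)-m_N)} \ \longrightarrow \ \sum_{i\ge1}\sum_{z\in\Z^2}\del_{(X_i,\,H_i-\Theta_i(z))}
\ee
for the vague topology on $[0,1]^2\times(-\infty,\infty]$. Given $Z$, the points $(X_i,H_i)$ form a Poisson process with intensity $c_VZ(dx)e^{-\ga h}dh$. The functions $\Theta_i:\Z^2\ra[0,\infty)$ are i.i.d. and independent of $Z$ and of these points. They have minimum $0$ and tend to infinity at infinity.

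For $\beta>\ga$, the probability measure proportional to $\sum_{x\in D_N}e^{\beta\phi(x)}\del_{x/N}$ converges in law to $\sum_ip_i\del_{X_i'}$. Here the $X_i'$ are, given $Z$, i.i.d. with law $Z/|Z|$, and $(p_i)$ is an independent Poisson-Dirichlet sequence with parameter $\ga/\beta$.
\end{theorem}

We obtain these results by constructing $\phi$ and a Gaussian field from the same noise. Let $(\Om,\mathcal F,P)$ be generated by independent two-sided Brownian motions $W_x$, $x\in\Z^2$. Let $\phi_D$ and $\psi_D$ be the stationary solutions, with zero boundary values, of the Langevin equations
\be \label{G1}
\begin{aligned}
d\phi_D(t,x)&=-\na^*V'(\na\phi_D)(t,x)\,dt+\sqrt2\,dW_x(t),\\
d\psi_D(t,x)&=-\ah\na^*\na\psi_D(t,x)\,dt+\sqrt2\,dW_x(t), \qquad x\in D.
\end{aligned}
\ee
At each time $\phi_D$ has the law (\ref{B1}) and $\psi_D$ is a Gaussian free field. For $T\ge0$ let $\mathcal G_T$ be generated by the increments of all the $W_x$ during $[-T,0]$, and let $E_T$ be conditional expectation given $\mathcal G_T$.

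\begin{theorem}
Let $V$ and $\ah$ be as in Theorem 1.1. The difference $w_D(x)=\phi_D(0,x)-\psi_D(0,x)$ has mean zero, and there exist $C,\al>0$, depending only on $\la,\La$, such that for all squares $D$ and $x\in D$,
\be \label{H1}
\|w_D(x)-E_Tw_D(x)\|_p\le Cp^{3/4}(1+T)^{-\al}, \quad p\ge2, \ T\ge0.
\ee
There is also a field $w_\infty(x)$, $x\in\Z^2$, covariant under lattice translations of the noise, such that
\be \label{I1}
\|w_D(x)-w_\infty(x)\|_2\le C\dist(x,D^c)^{-\al}.
\ee
\end{theorem}

The case $T=0$ of (\ref{H1}) shows that every exponential moment of $w_D(x)$ is bounded uniformly in $D$ and $x$. In contrast, each of the two fields has variance of order $\log N$ in the bulk.

The order of magnitude $\log N$ for the maximum of (\ref{B1}) goes back to Deuschel and Giacomin \cite{dg}. Belius and Wu \cite{bw} proved the law of large numbers $\max\phi/\log N\ra2\sqrt g$. Wu and Zeitouni \cite{wz} then proved tightness about the mean along a subsequence, and Schweiger, Wu and Zeitouni \cite{swz} proved it along the full sequence. These are the closest results known to us. They rest on the harmonic coupling of Miller \cite{mi}, assume that $V''$ is Lipschitz, and identify the centering only to leading order.

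Our method comes from the paper of Conlon and Spencer \cite{cs}, which builds on \cite{cn}. There the corrector is written as a Neumann series in a singular integral operator of $L^2$ norm at most one. By interpolation the series also converges in a slightly stronger norm. As a result, the averaged Green's function differs from the homogenized one by a term which decays faster by a small power. A parabolic version is given in \cite{cf}, and weighted norms were applied to gradient fields in \cite{cs2}. The point of the present paper is that in two dimensions any such gain is enough to control the extreme values, provided it holds with very high probability. The variance of $\phi_D(0,x)$ is bounded by the time integral of the squared $\ell^2$ norm of a parabolic Green's function, which behaves like $\int dt/t$. For $w_D(x)$ the integrand is the squared norm of a difference of two Green's functions, and the integral converges.

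Several other ideas are borrowed. Langevin dynamics driven by a common noise were used by Funaki and Spohn \cite{fs}. The De Giorgi-Nash theory was applied to them in \cite{gos}, and quantitative homogenization in \cite{aw,ad}. Armstrong and Dario \cite{ad} also saw that the noise can make up for a lack of regularity of $V''$. Our measure of homogenization on a block is in the spirit of \cite{akm}, and we estimate it by Tartar's oscillating test functions \cite{ta}. Bauerschmidt and Hofstetter \cite{bh} found the law of the maximum of the sine-Gordon field by coupling it to a free field. In their setting the difference field is continuous on the macroscopic scale. Here it varies on the lattice scale, is unbounded, and is correlated with the Gaussian field, so its values at the Gaussian peaks need a separate argument (Lemma 4.1). The Gaussian extreme value theory is taken from \cite{bl2,dz}.

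In \S3 and \S4 we deduce Theorems 1.1--1.3 from the Green's function estimate, which is proved in \S5 and \S6. Unless stated otherwise, $C,c,\al$ are positive constants which depend only on $\la,\La$ and may change from line to line.

\section{Langevin Representation and Estimates}
We begin by collecting the facts about parabolic equations which will be needed. For $x\in\Z^2$ let $|x|$ be the maximum norm, and put $B(x,r)=\{y:|y-x|\le r\}$ and $\mathcal C_r(t,x)=[t-r^2,t]\times B(x,r)$. An \emph{environment} is a function $a(t,e)$ with values in $[\la,\La]$, continuous in $t$. Let $G_a(t,x;s,y)$ be the Green's function on $\Z^2$ for
\be \label{A2}
\pa_tu+\na^*a\na u=0,
\ee
and let $G_{a,D}$ be the Dirichlet Green's function on a square $D$ of side $N$. Both are taken to be zero for $t<s$. For $t\ge s$ the sum of $G_a$ over either space variable is $1$, and $0\le G_{a,D}\le G_a$ on $D\times D$. As an operator on $\ell^2(D)$, $G_{a,D}$ has norm at most $\exp[-c(t-s)/N^2]$.

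We use two estimates of De Giorgi-Nash-Aronson type, valid for every environment; see \cite[Appendix B]{gos} and \cite{dd,acs}. The first is
\be \label{B2}
G_a(t,x;s,y)\le\frac{C}{1+t-s}\exp\Big[-\frac{c|x-y|}{\sqrt{1+t-s}}\Big], \quad t\ge s.
\ee
The second is that for some $\kappa\in(0,1)$, depending only on $\la,\La$, any solution of (\ref{A2}) in $\mathcal C_R(t,x)$ satisfies
\be \label{C2}
\osc_{\mathcal C_r(t,x)}u \ \le \ C(r/R)^\kappa\osc_{\mathcal C_{R+1}(t,x)}u, \qquad 1\le r\le R.
\ee
For a constant $\mu$ one has $G_\mu(t,x;0,y)=p_{\mu t}(x-y)$, where $p_t$ is the kernel of $e^{-t\na^*\na}$. It obeys the standard bounds
\be \label{D2}
|\na^kp_t(x)|\le C(1+t)^{-1-k/2}\exp\big[-c|x|/\sqrt{1+t}\,\big], \quad 0\le k\le3.
\ee

The drift in (\ref{G1}) is $C^1$, Lipschitz and strongly monotone on $\R^D$. Hence $\phi_D$ is the limit as $s\ra-\infty$ of the solution started from $0$ at time $s$. Since $V$ is even, $\phi_D$ is an odd function of the noise, and so it has mean zero. The same applies to $\psi_D$.

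Let $\Gamma_D$ be the group generated by the reflections in the four lines which bound $D$. Its mirrors form a grid of spacing $N$. From now on we extend $\phi_D$ and $\psi_D$ to $\Z^2$ by odd reflection, so that they vanish on the mirrors. The environment
\be \label{E2}
a_D(t,e)=V''(\na\phi_D(t,e))
\ee
is then invariant under $\Gamma_D$. For any invariant environment the method of images gives
\be \label{F2}
G_{a,D}(t,x;s,y)=\sum_{\sigma\in\Gamma_D}{\rm sgn}(\sigma)\,G_a(t,x;s,\sigma y), \quad y\in D.
\ee
We use (\ref{F2}) to define the left side for all $x\in\Z^2$.

Differentiation of (\ref{G1}) shows that the Malliavin derivative of $\phi_D$ with respect to the noise at $(s,y)$ is
\be \label{G2}
\mathcal D_{s,y}\phi_D(t,x)=\sqrt2\,G_{a_D,D}(t,x;s,y), \quad y\in D.
\ee
For $\psi_D$ one replaces $a_D$ by $\ah$. We combine (\ref{G2}) with the Gaussian Poincar\'e inequality in $L^p$ \cite{pi}, applied conditionally on $\mathcal G_T$. For a Malliavin differentiable function $F$ of the noise before time $0$, it states that
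\be \label{H2}
\|F-E_TF\|_p\le C\sqrt p \ \Big\|\int_{-\infty}^{-T}\sum_y|\mathcal D_{s,y}F|^2\,ds\Big\|_{p/2}^{1/2}, \quad p\ge2, \ T\ge0.
\ee

Let $\|F\|_*=\sup_{p\ge2}p^{-1/2}\|F\|_p$ be the sub-Gaussian norm. Then $P(|F|>u\|F\|_*)\le Ce^{-cu^2}$, and taking the maximum of $n$ variables costs a factor at most $C\sqrt{\log(n+1)}$ in this norm.

\begin{lem}
For any square $D$, edge $e$, point $(t,x)$, and $r\ge1$, $T\ge0$,
\begin{gather}
\big\|\osc_{\mathcal C_r(t,x)}\phi_D\big\|_*\le C\log(1+r), \label{I2}\\
\|\na\phi_D(0,e)-E_T\na\phi_D(0,e)\|_*\le C(1+T)^{-\kappa/2}. \label{J2}
\end{gather}
If the squares $D,D'$ both contain $B(x,\rho)$ with $\rho\ge1$, and $x$ is an end of $e$, then
\be \label{K2}
\Big\|\sup_{t-1\le s\le t}|\na\phi_D(s,e)-\na\phi_{D'}(s,e)|\Big\|_*\le C\rho^{-\kappa/2}.
\ee
\end{lem}
\begin{proof}
We may take $t=0$. By (\ref{B2}), the $\ell^2(D)$ norm of $G_{a_D,D}(t',x';s,\cdot)$ is at most $C(1+t'-s)^{-1/2}$. Hence a solution on $D$ with data of $\ell^2$ norm one at time $s$ is bounded by this quantity at time $t'$. Its odd extension solves (\ref{A2}) on $\Z^2$. It follows from (\ref{C2}) and duality that
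\[
\|G_{a_D,D}(0,x;s,\cdot)-G_{a_D,D}(t',x';s,\cdot)\|_{\ell^2(D)}\le Cr^\kappa|s|^{-(1+\kappa)/2}
\]
when $(t',x')\in\mathcal C_r(0,x)$ and $s\le-16r^2$. For $s>-16r^2$ we bound the two kernels separately. Now (\ref{G2}), (\ref{H2}) yield (\ref{J2}), and also
\[
\|\phi_D(0,x)-\phi_D(t',x')\|_*\le C\sqrt{\log(1+r)}.
\]
In particular $\|\na\phi_D(s,e)\|_*\le C$. By (\ref{G1}), the oscillation of $\phi_D(\cdot,y)$ over a unit time interval therefore has bounded sub-Gaussian norm. On taking the maximum over the $O(r^4)$ sites and unit intervals we get (\ref{I2}).

The noise cancels in $\phi_D-\phi_{D'}$. This function thus solves (\ref{A2}) in $\mathcal C_\rho(0,x)$, with an environment given by difference quotients of $V'$. By (\ref{C2}) and (\ref{I2}) the left side of (\ref{K2}) is at most $C\rho^{-\kappa}\log(2+\rho)$.
\end{proof}

The lemma applies equally to $\psi_D$, which corresponds to a quadratic potential.

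\section{Coupling estimates from Green's function estimates}
The constant $\ah$ is supplied by the following theorem, whose proof we defer to \S5 and \S6.

\begin{theorem}
There exist $\ah\in[\la,\La]$ depending only on $V$, and $C,\al>0$ depending only on $\la,\La$, with the following property. If $D$ is a square of side $N$, $1\le T\le N^3$ and $x,y\in\Z^2$, then
\be \label{A3}
P\Big(|G_{a_D}(T,x;0,y)-G_{\ah}(T,x;0,y)|>CT^{-1-\al}\Big)\le C\exp[-T^\al].
\ee
\end{theorem}

\begin{proof}[Proof of Theorem 1.3]
For $x,y\in D$ put
\[
R_T(x,y)=G_{a_D,D}(0,x;-T,y)-G_{\ah,D}(0,x;-T,y), \qquad M_T=\sum_{y\in D}|R_T(x,y)|.
\]
Then $M_T\le2$ and $|R_T|\le C/(1+T)$. By (\ref{F2}), $M_T$ is at most the sum over $y\in\Z^2$ of $|G_{a_D}-G_{\ah}|(0,x;-T,y)$. If $1\le T\le N^3$, we apply (\ref{A3}) and stationarity in time to the terms with $|y-x|\le T^{1/2+\al/4}$, and (\ref{B2}) to the others. If $T>N^3$, then $M_T\le2Ne^{-cT/N^2}\le C/T$. Hence, with a smaller $\al$,
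\[
P(M_T>CT^{-\al})\le C\exp[-T^\al], \quad T\ge1.
\]
It follows that $\|M_T\|_p\le C\min\{1,pT^{-\al}\}\le Cp^{1/2}T^{-\al/2}$. Reducing $\al$ again, we have
\be \label{B3}
\Big\|\sum_{y\in D}R_T(x,y)^2\Big\|_p\le Cp^{1/2}(1+T)^{-1-\al}, \quad p\ge1, \ T\ge0.
\ee
Since $\mathcal D_{-T,y}w_D(x)=\sqrt2R_T(x,y)$, the inequality (\ref{H1}) follows from (\ref{H2}) and (\ref{B3}).

To prove (\ref{I1}), set $w_D(t,\cdot)=\phi_D(t,\cdot)-\psi_D(t,\cdot)$ and $\Xi_D=V'(\na\phi_D)-\ah\na\phi_D$. Then $\pa_tw_D+\ah\na^*\na w_D=-\na^*\Xi_D$ in $D$. Thus for $T\ge1$,
\begin{multline} \label{C3}
w_D(x)=\sum_{y\in D}G_{\ah,D}(T,x;0,y)\,w_D(-T,y)\\
-\int_0^T\sum_{y\in D}G_{\ah,D}(t,x;0,y)\,\na^*\Xi_D(-t,y)\,dt.
\end{multline}
The first term has mean zero. Its Malliavin derivative at time $-T-t$ has squared $\ell^2$ norm at most $C/T$, by (\ref{B2}) and because the Green's functions are contractions. By (\ref{B3}) and convexity, the expectation of this squared norm is also at most $C(1+t)^{-1-\al}$. We use the former bound for $t\le\sqrt T$ and the latter for $t>\sqrt T$. Then (\ref{H2}) shows that the first term has $L^2$ norm at most $CT^{-\al}$, for a smaller $\al$.

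Suppose now that $D$ and $D'$ contain $B(x,\rho)$ with $\rho\ge2$. The random walk with generator $-\ah\na^*\na$ leaves $B(x,\rho/2)$ before time $T$ with probability at most $CT/\rho^2$. Also $\|\Xi_D\|_2\le C$ by (\ref{I2}). So in the second term of (\ref{C3}) we may replace $G_{\ah,D}$ by $G_{\ah}$ and restrict $y$ to $B(x,\rho/2)$, with an error at most $CT^2/\rho^2$ in $L^2$. For these $y$, (\ref{K2}) gives $\|\na^*\Xi_D-\na^*\Xi_{D'}\|_2\le C\rho^{-\kappa/2}$. We conclude that
\[
\|w_D(x)-w_{D'}(x)\|_2\le C\big[T^{-\al}+T^2\rho^{-2}+T\rho^{-\kappa/2}\big].
\]
On choosing $T=\rho^{\kappa/4}$, we see that $w_\infty(x)=\lim_{\rho\ra\infty}w_{B(x,\rho)}(x)$ exists in $L^2$ and satisfies (\ref{I1}). It is translation covariant by construction.
\end{proof}

\section{Extreme values from coupling estimates}
Throughout this section $D=D_N$, and $\phi$, $\psi$ and $w=\phi-\psi$ denote the fields at time $0$. Call $x\in D_N$ a \emph{peak} if it maximizes $\psi$ over $B(x,\sqrt N)\cap D_N$. List the peaks as $x_1,x_2,\dots$ in order of decreasing height. We need three known results on the Gaussian free field, which we state in our normalization.

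\smallskip
\noindent(i) \cite[Theorem 2.1]{bl2}. The sequence
\[
\big(x_i/N, \ \psi(x_i)-m_N, \ \psi(x_i+\cdot)-\psi(x_i)\big), \quad i\ge1,
\]
converges in law, for the product topology, to $(X_i,H_i,S_i)$, $i\ge1$. Given $Z$, the $(X_i,H_i)$ are the points of a Poisson process on $(0,1)^2\times\R$ with intensity $Z(dx)e^{-\ga h}dh$, listed by decreasing height. The $S_i\in\R^{\Z^2}$ are i.i.d. and independent of these points.

\smallskip
\noindent(ii) \cite[Theorem 1.1]{dz}. Fix $A>0$. The probability that there are $x,y\in D_N$ with $\psi(x),\psi(y)\ge m_N-A$ and $R\le|x-y|\le N/R$ tends to $0$ when $N\ra\infty$ and then $R\ra\infty$.

\smallskip
\noindent(iii) \cite[Theorem 2.6]{bl2}. For each $\beta>\ga$ the variables $\Sigma=\sum_{x\in D_N}e^{\beta(\psi(x)-m_N)}$, $N\ge2$, are tight.

\smallskip
By (ii), the choice of norm in the definition of a peak is immaterial.

A bound on the moments of $w(x)$ does not by itself control $w$ at the peaks, since these are chosen from among $N^2$ sites. It is the decay in $T$ in (\ref{H1}) which gives this control.

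\begin{lem}
Fix $\beta>\ga$.

\noindent{\rm(a)} Fix $K,\al'>0$. The variables $\sum_{x\in D_N}\exp[\beta(\psi(x)-m_N)+|U(x)|]$ form a tight family, as $N$ varies and $U$ ranges over all mean zero fields such that
\be \label{A4}
\|U(x)-E_TU(x)\|_p\le Kp^{3/4}(1+T)^{-\al'}, \quad x\in D_N, \ p\ge2, \ T\ge0.
\ee
{\rm(b)} Fix $T$. The variables $\sum_{x\in D_N}e^{\beta(\psi(x)-m_N)}|U(x)|$ form a tight family, as $N$ varies and $U$ ranges over all $\mathcal G_T$ measurable fields with $\max_x\|U(x)\|_2\le1$.

\noindent In both cases, for fixed $A$ the variables $\max\{|U(x)|:x\in D_N, \ \psi(x)\ge m_N-A\}$ form a tight family.
\end{lem}
\begin{proof}
In this proof constants may depend on $\beta,K,\al'$. For $k\ge0$ write $\psi=\psi_k'+\psi_k''$ with $\psi_k'=E_{2^k}\psi$. Then $\psi_k''$ depends only on the noise before time $-2^k$. The variable $\psi_k'(x)$ is centered Gaussian, with variance at most $C(k+1)$ by (\ref{B2}). Put $\Sigma_k=\sum_xe^{\beta(\psi_k''(x)-m_N)}$.

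The reflection argument of L\'evy shows that
\be \label{B4}
P\big(\sup_k\Sigma_k>L\big)\le2P(\Sigma>L).
\ee
Indeed, let $\Sigma'$ be the value taken by $\Sigma$ when the sign of the noise after time $-2^k$ is reversed. By convexity $\Sigma+\Sigma'\ge2\Sigma_k$. So, conditionally on the noise before time $-2^k$, one has $\Sigma\ge\Sigma_k$ with probability at least $1/2$. That noise determines the event that $k$ is the largest index $\le n$ with $\Sigma_k>L$. On summing over $k$ and letting $n\ra\infty$ we obtain (\ref{B4}).

Let $\Om_L$ be the event that $\Sigma\le L$ and $\sup_k\Sigma_k\le L$. By (iii) and (\ref{B4}), its probability tends to $1$ as $L\ra\infty$, uniformly in $N$. Suppose the variables $F(x)\ge0$ are $\mathcal G_{2^k}$ measurable. Independence and the Schwarz inequality give
\begin{multline} \label{C4}
\Big\langle 1_{\Om_L}\sum_xe^{\beta(\psi(x)-m_N)}F(x)\Big\rangle\\
\le\sum_x\big\langle 1_{\{\Sigma_k\le L\}}e^{\beta(\psi_k''(x)-m_N)}\big\rangle\big\langle e^{\beta\psi_k'(x)}F(x)\big\rangle\le CL\,2^{Ck}\max_x\|F(x)\|_2.
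\end{multline}
This proves (b).

For (a), write $U=\sum_{k\ge0}U_k$, where $U_0=E_1U$ and $U_k=E_{2^k}U-E_{2^{k-1}}U$ for $k\ge1$. Put $L_k=(1-2^{-\al'/2})^{-1}2^{\al'k/2}|U_k|$. Then $|U|\le\sup_kL_k$, and so
\[
e^{|U|}\le e+\sum_{k\ge0}F_k, \qquad F_k=e^{L_k}1_{\{L_k>1\}}.
\]
From (\ref{A4}) we have $\|L_k(x)\|_p\le Cp^{3/4}2^{-\al'k/2}$ for all $p\ge2$. Hence $\langle e^{4L_k(x)}\rangle\le C$, and $P(L_k(x)>1)\le C_n2^{-4nk}$ for every $n$. Thus $\|F_k(x)\|_2\le C_n2^{-nk}$ for every $n$. Since $F_k$ is $\mathcal G_{2^k}$ measurable, we can sum (\ref{C4}) over $k$, and (a) follows. The last assertion holds because each term of a sum is at most the whole sum.
\end{proof}

\begin{proposition}
The sequence $\big(x_i/N, \ \psi(x_i)-m_N, \ \phi(x_i+\cdot)-\psi(x_i)\big)$, $i\ge1$, converges in law to $(X_i,H_i,Y_i)$, $i\ge1$. Here the $(X_i,H_i)$ are as in {\rm(i)}, and the $Y_i\in\R^{\Z^2}$ are i.i.d. and independent of them.
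\end{proposition}
\begin{proof}
We first express the recent noise in terms of $\psi$ and an independent field. Put $J(s,y)=W_y(0)-W_y(-s)$, and let $\mathcal A=\ah\na^*\na$ on $\ell^2(D_N)$ with Dirichlet conditions. The covariance of $\psi$ is $\mathcal A^{-1}$, and its covariance with $J(s,\cdot)$ is $\sqrt2\mathcal A^{-1}(1-e^{-s\mathcal A})$. Therefore the Gaussian process
\[
J^\perp(s,\cdot)=J(s,\cdot)-\sqrt2\,(1-e^{-s\mathcal A})\psi
\]
is independent of $\psi$. The covariance of $J^\perp(s,\cdot)$ and $J^\perp(s',\cdot)$ is the operator
\be \label{D4}
\min(s,s')-2\int_0^s\big[e^{-t\mathcal A}-e^{-(t+s')\mathcal A}\big]\,dt.
\ee
For fixed $s,s'$ its kernel tends to zero at large separation, uniformly in $N$. Far from the boundary it approaches a translation invariant kernel. Now define
\[
J^R(s,y)=J^\perp(s,y)+\sqrt2\sum_{|z|\le R}p_{\ah s}(z)\,[\psi(y)-\psi(y+z)].
\]
By (\ref{F2}), $J-J^R$ is the corresponding sum over $|z|>R$. By (\ref{J2}) it satisfies (\ref{A4}) with $\al'=\kappa/2$ and $K=C\sum_{|z|>R}|z|\,p_{\ah s}(z)$, which tends to $0$ as $R\ra\infty$.

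Next we approximate $w$ by fields of the form
\be \label{E4}
\tilde w(x)=F\big(J^R(s_1,x+y_1),\dots,J^R(s_m,x+y_m)\big),
\ee
where $F$ is bounded and Lipschitz, and $F,R,s_j,y_j$ do not depend on $N$. We claim that for each $n\ge1$ these can be chosen so that
\be \label{F4}
\limsup_{N\ra\infty}P\big(|w(x)-\tilde w(x)|>1/n \text{ for some } x\in D_N' \text{ with } \psi(x)\ge m_N-n\big)\le1/n.
\ee
Here $D_N'$ is the set of sites at distance at least $\sqrt N$ from $D_N^c$.

The choice is made in three steps. By (\ref{H1}), the fields $(1+T)^{\al/2}(w-E_Tw)$ satisfy (\ref{A4}) with $\al'=\al/2$, uniformly in $T$. So Lemma 4.1(a) lets us replace $w$ by $E_Tw$ for a large fixed $T$. We then approximate $E_Tw_\infty(0)$ in $L^2$, to within $\ve$, by a bounded Lipschitz function $F$ of finitely many $J(s_j,y_j)$ with $s_j\le T$. By (\ref{I1}) and translation covariance, the translate of this function by $x\in D_N'$ is within $\ve+CN^{-\al/2}$ of $E_Tw(x)$. For small $\ve$, Lemma 4.1(b) allows this second replacement. Finally, Lemma 4.1(a) and the Lipschitz property of $F$ let us replace $J$ by $J^R$ for large $R$. This proves (\ref{F4}).

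Let $\mathcal L_N$ be the law of the sequence in the proposition, and let $\mathcal L_N^n$ be its law when $\phi$ is replaced by $\psi+\tilde w$. Distinct peaks are more than $\sqrt N$ apart. By (i), each $x_i+z$ lies in $D_N'$ with probability tending to $1$. Hence by (\ref{D4}), conditionally on $\psi$, the fields $J^\perp(\cdot,x_i+\cdot)$ converge in finite dimensional distributions to independent copies of one Gaussian field. Now $\tilde w(x_i+z)$ is a continuous function of finitely many values of $J^\perp(\cdot,x_i+\cdot)$ and of $\psi(x_i+\cdot)-\psi(x_i)$. It follows from (i) that $\mathcal L_N^n$ converges to a law $\mathcal L^n$ of the product form stated in the proposition.

For fixed $i,z$ the variable $\psi(x_i+z)-m_N$ is tight, by (i). So (\ref{F4}) implies that the Prokhorov distance from $\mathcal L_N$ to $\mathcal L_N^n$ tends to $0$ when $N\ra\infty$ and then $n\ra\infty$. Thus $\mathcal L_N$ is a Cauchy sequence, and its limit is $\lim_n\mathcal L^n$. The product form is preserved under weak limits.
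\end{proof}

\begin{proof}[Proof of Theorems 1.1 and 1.2]
We first show that for every $A$,
\be \label{G4}
\lim_{n\ra\infty}\limsup_{N\ra\infty}P\Big(\phi(x)\ge m_N-A \text{ for some } x\in D_N\setminus\bigcup_{i\le n}B(x_i,n)\Big)=0.
\ee
By (\ref{H1}) and Lemma 4.1(a), for each $\beta>\ga$ the variables
\be \label{H4}
\sum_{x\in D_N}\exp\big[\beta(\psi(x)-m_N+2|w(x)|)\big]
\ee
are tight. If $\phi(x)\ge m_N-A$ and $\psi(x)\le m_N-A'$, then the term $x$ of (\ref{H4}) is at least $e^{\beta(A'-2A)}$. So for large $A'$, with probability close to $1$, every $x$ with $\phi(x)\ge m_N-A$ has $\psi(x)\ge m_N-A'$. Off the event in (ii) with parameters $A',R$, and for large $N$, the maximizer of $\psi$ in $B(x,2\sqrt N)\cap D_N$ is then within distance $R$ of $x$. It is therefore a peak, of height at least $m_N-A'$. The number of such peaks is tight by (i), and (\ref{G4}) follows.

By Proposition 4.1, the part of the left side of (\ref{F1}) which comes from $\bigcup_{i\le n}B(x_i,n)$ converges in law to
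\be \label{I4}
\sum_{i\le n}\sum_{|z|\le n}\del_{(X_i,\,H_i+Y_i(z))}.
\ee
Consider the event that $H_i+Y_i(z)>-A$ for some $(i,z)$ outside the range of this sum. It is open, so by Proposition 4.1 its probability is at most the upper limit over $N$ in (\ref{G4}). Hence (\ref{I4}) with $n=\infty$ has finitely many points above each level, and it is the limit in law of the left side of (\ref{F1}).

In particular $Y_i(z)\ra-\infty$ as $|z|\ra\infty$, and $Y_i^*=\max_zY_i(z)$ is finite. Given $Z$, the points $(X_i,H_i+Y_i^*)$ form a Poisson process with intensity $c_VZ(dx)e^{-\ga h}dh$, where
\be \label{J4}
c_V=\big\langle e^{\ga Y_1^*}\big\rangle>0.
\ee
Only finitely many of them lie above level $0$, and $|Z|>0$, so $c_V<\infty$. By the mapping theorem for Poisson processes, these points carry i.i.d. marks $\Theta=Y^*-Y$, whose law is that of $Y_1^*-Y_1$ weighted by $e^{\ga Y_1^*}/c_V$. After relabeling the points this is (\ref{F1}). The probability that there is no point above level $t$ is the right side of (\ref{E1}).

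Now let $\beta>\beta'>\ga$. The sites with $\phi(x)<m_N-A$ contribute at most $e^{-(\beta-\beta')A}\sum_xe^{\beta'(\phi(x)-m_N)}$ to $\sum_xe^{\beta(\phi(x)-m_N)}$. By the tightness of (\ref{H4}) for $\beta'$, this contribution is negligible as $A\ra\infty$. Hence $\sum_xe^{\beta(\phi(x)-m_N)}\del_{x/N}$ converges in law to the finite measure
\[
\sum_ie^{\beta H_i'}\del_{X_i}, \qquad H_i'=H_i+\beta^{-1}\log\sum_ze^{\beta Y_i(z)}.
\]
As before, the $(X_i,H_i')$ are conditionally Poisson, with intensity a finite multiple of $Z(dx)e^{-\ga h}dh$. The weights $e^{\beta H_i'}$ thus have intensity proportional to $u^{-1-\ga/\beta}du$. Their normalization is by definition Poisson-Dirichlet with parameter $\ga/\beta$.
\end{proof}

\section{Finite Range Environment}
We turn to the proof of Theorem 3.1. In this section we obtain a rate of homogenization for environments which depend on the noise only within a bounded distance.

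A \emph{block} of side $\ell\ge2$ is a set $Q=I\times\square$ with $I=[t_0,t_0+\ell^2]$ and $\square=x_0+\{0,\dots,\ell\}^2$. Its edges are those with both ends in $\square$. For a function $F$ of the sites or edges of $Q$ we put $|F|_Q^2=\ell^{-4}\int_I\sum F^2\,dt$. For a function of edges, $[F]_Q\in\R^2$ is the vector with components $\ell^{-4}\int_I\sum F_i\,dt$. In this last sum the edges running along the boundary of $\square$ have weight $1/2$, so that $\ell^4[F]_Q$ is additive when blocks are fitted together.

A \emph{solution in $Q$} is a function $u\in H^1(I,\R^\square)$ which satisfies (\ref{A2}) at the interior sites of $\square$. We put $\|u\|_Q=|\na u|_Q+|\pa_tu|_Q$. For $\mu\in[\la,\La]$ define
\be \label{A5}
\E(Q,a,\mu)=\sup\big\{\,|[(a-\mu)\na u]_Q| \ : \ u \text{ a solution in } Q, \ \|u\|_Q\le1\big\}.
\ee
This quantity is bounded by $C$ and is Lipschitz in $\mu$. It depends only on the values of $a$ in $Q$, and is unchanged if $Q$ and $a$ are reflected together. We measure the distance between two environments by
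\be \label{B5}
d_Q(a,a')=\sup\Big|\int_s^t(a-a')(t',e)\,dt'\Big|,
\ee
where the supremum is over the edges $e$ of $Q$ and over $s,t\in I$ with $|t-s|\le1$.

\begin{lem}
For any block $Q$, environments $a,a'$ and $\mu,\mu'\in[\la,\La]$,
\begin{gather}
\E(Q,a,\mu)\le C\E(Q,a',\mu)+Cd_Q(a,a'), \label{C5}\\
|\mu-\mu'|\le C\E(Q,a,\mu)+C\E(Q,a,\mu'). \label{D5}
\end{gather}
If $Q$ has side $2\ell$ and is divided into $16$ blocks $Q'$ of side $\ell$, then $\E(Q,a,\mu)\le C\sum_{Q'}\E(Q',a,\mu)$.
\end{lem}
\begin{proof}
The last statement follows from additivity. For (\ref{D5}), take the solution which equals the first coordinate function at time $t_0$ and on the boundary of $\square$. The energy estimate gives $\|u\|_Q\le C$, and summation along rows shows that the first component of $[\na u]_Q$ is $1$.

To prove (\ref{C5}), let $\del=d_Q(a,a')\le\La$ and $A(t,e)=\int_{t_0}^t\exp[s-t]\,(a-a')(s,e)\,ds$. Then $a-a'=A+\pa_tA$, and an integration by parts shows that $|A|\le C\del$. If $u$ is a solution for $a$ with $\|u\|_Q\le1$, then
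\[
(a-a')\na u=F+\pa_tF', \qquad F=A(\na u-\na\pa_tu), \quad F'=A\na u,
\]
and $|F|_Q+|F'|_Q\le C\del$. Let $u+v$ be the solution for $a'$ such that $v$ vanishes at time $t_0$ and on the boundary of $\square$. Let $f$ equal $\na^*F'$ at interior sites and $0$ on the boundary. Then $v-f$ also has zero initial and boundary values, and
\[
(\pa_t+\na^*a'\na)(v-f)=\na^*(F-a'\na f).
\]
The energy estimate yields $|\na v|_Q\le C\del$. The equation for $u+v$ then gives $\|u+v\|_Q\le C$. Now average the identity
\[
(a-\mu)\na u=(a'-\mu)\na(u+v)-(a'-\mu)\na v+F+\pa_tF'
\]
over $Q$. The first three terms contribute at most $C\E(Q,a',\mu)+C\del$. The last contributes at most $C\del$, because $F'$ vanishes at time $t_0$, and $|\na u|$ at the final time is at most $\int_I(|\na u|+|\na\pa_tu|)\,dt$.
\end{proof}

Let $\tau_{t,x}$ be the space-time translations of the noise, and let $\mathcal F_R$ be generated by the entire paths $W_y$ with $|y|\le R$. Note that $\mathcal F_R$ is invariant under time translations. We say that a random environment has \emph{range} $\rho\ge1$ if $a_i(t,x)=a_i\circ\tau_{t,x}$ for $\mathcal F_\rho$ measurable variables $a_1,a_2$, and if its law is invariant under the symmetries of $\Z^2$. We fix such an environment for the rest of this section, and identify a stationary field with its value at the origin.

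For $\eta>0$ and $j=1,2$ let $\chi=\chi_j$ be the unique bounded solution on $\R\times\Z^2$ of the adjoint corrector equation
\be \label{E5}
\eta\chi-\pa_t\chi+\na^*a({\bf e}_j+\na\chi)=0.
\ee
It is stationary. Write $a=\La(1-b)$, so that $0\le b\le1-\la/\La$, and put $\Phi=b({\bf e}_j+\na\chi)$. Then (\ref{E5}) gives
\be \label{F5}
\chi=\La\int_0^\infty e^{-\eta t}\sum_x\na p_{\La t}(x)\cdot\Phi\circ\tau_{t,x}\,dt.
\ee
Hence $\na\chi=\mathcal T\Phi$, where $\mathcal T$ is the operator on $L^2(\Om,\mathbf C^2)$ defined by
\be \label{G5}
(\mathcal TF)_i=\La\sum_x\int_0^\infty e^{-\eta t}\,[\na p_{\La t}(x-{\bf e}_i)-\na p_{\La t}(x)]\cdot F\circ\tau_{t,x}\,dt.
\ee
In the spectral representation where $\tau_{t,x}$ acts as $e^{i\omega t+i\xi\cdot x}$, this operator is multiplication by
\[
\frac{\La\,e(\xi)e(\xi)^*}{\eta-i\omega+\La\,e(\xi)^*e(\xi)}, \qquad e_k(\xi)=e^{i\xi_k}-1.
\]
Thus $\|\mathcal T\|\le1$, and $\mathcal T$ annihilates constants. Since $\Phi=b{\bf e}_j+b\mathcal T\Phi$, there is an $L^2$ convergent Neumann series
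\be \label{H5}
\Phi=\sum_{n\ge0}(b\mathcal T)^nb\,{\bf e}_j.
\ee

Following the idea of \cite{cs}, we show that (\ref{H5}) converges in a stronger norm. For $k\ge0$ let $\Pi_k$ be conditional expectation given $\mathcal F_{2^k\rho}$. Put $\Delta_0=\Pi_0$ and $\Delta_k=\Pi_k-\Pi_{k-1}$ for $k\ge1$. Let $\mathcal H_\theta$ be the Hilbert space with norm
\be \label{I5}
\|F\|_{(\theta)}^2=\sum_{k\ge0}4^{\theta k}\|\Delta_kF\|_2^2,
\ee
so that $\mathcal H_0=L^2$. Independence enters only through the following inequality. If each $F_x$ has mean zero and depends only on the paths $W_y$ with $|y-x|\le R$, where $R\ge1$, then
\be \label{J5}
\Big\|\sum_xF_x\Big\|_2^2\le CR^2\sum_x\|F_x\|_2^2.
\ee

\begin{lem}
There exist $\theta\in(0,1/2]$ and $C$, depending only on $\la,\La$, such that $\|\Phi\|_{(\theta)}+\|\na\chi\|_{(\theta)}\le C$ for all $\eta>0$.
\end{lem}
\begin{proof}
Let $F$ be in the range of $\Delta_m$, and let $k\ge m+2$. In computing $\mathcal TF$ we may subtract the mean from $F$. The term $x$ in (\ref{G5}) then has mean zero and depends only on the $W_y$ with $|y-x|\le2^m\rho$. By (\ref{D2}) its norm is at most $C(1+|x|)^{-2}\|F\|_2$. It is annihilated by $\Delta_k$ if $|x|\le2^{k-2}\rho$. So (\ref{J5}) implies
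\[
\|\Delta_k\mathcal TF\|_2^2\le C4^m\rho^2\sum_{|x|>2^{k-2}\rho}|x|^{-4}\,\|F\|_2^2\le C4^{m-k}\|F\|_2^2.
\]
For $k<m+2$ we use $\|\mathcal T\|\le1$. In all cases $2^{(k-m)/2}\|\Delta_k\mathcal T\Delta_m\|\le C2^{-|k-m|/2}$. Therefore $\mathcal T$ is bounded on $\mathcal H_{1/2}$, by a constant $C_0$ independent of $\eta$ and $\rho$. By interpolation with $\mathcal H_0$, its norm on $\mathcal H_\theta$ is at most $C_0^{2\theta}$ for $0\le\theta\le1/2$.

Multiplication by $b$ commutes with every $\Delta_k$, since $b$ is $\mathcal F_\rho$ measurable. Its norm on $\mathcal H_\theta$ is thus at most $1-\la/\La$. We choose $\theta>0$ so that $C_0^{2\theta}(1-\la/\La)<1$, and sum (\ref{H5}) in $\mathcal H_\theta$.
\end{proof}

\begin{proposition}
Suppose $a$ has range $\rho$, and let $\ell\ge\max(\rho,2)$ be an integer. There exists $\mu\in[\la,\La]$ such that $\langle\E(Q,a,\mu)\rangle\le C(\rho/\ell)^\al$ for every block $Q$ of side $\ell$.
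\end{proposition}
\begin{proof}
We may assume that $\ell/\rho$ is large. Take $\eta=\ell^{-2}$. By lattice symmetry $\langle a({\bf e}_j+\na\chi_j)\rangle=\mu{\bf e}_j$, for a scalar $\mu$ independent of $j$. On multiplying (\ref{E5}) by $\chi$ and taking the expectation, we find that
\[
\mu=\langle({\bf e}_j+\na\chi)\cdot a({\bf e}_j+\na\chi)\rangle+\eta\langle\chi^2\rangle=\langle a_j\rangle-\langle\na\chi\cdot a\na\chi\rangle-\eta\langle\chi^2\rangle.
\]
Hence $\la\le\mu\le\La$. The flux $q=a({\bf e}_j+\na\chi)-\mu{\bf e}_j$ has mean zero, and $\|q\|_{(\theta)}\le C$ by Lemma 5.2.

Suppose $F$ has mean zero, and $f:\Z^2\ra\R$ satisfies $\|f\|_{\ell^1}\le1$ and $\|f\|_{\ell^2}\le1/r$. Applying either (\ref{J5}) or the triangle inequality to each $\Delta_kF$, we get
\[
\Big\|\sum_xf(x)F\circ\tau_{t,x}\Big\|_2\le C\sum_k\min\{1,2^k\rho/r\}\|\Delta_kF\|_2\le C(\rho/r)^\theta\|F\|_{(\theta)}.
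\]
We use this for the average $q_r$ of the translates of $q$ by the vectors of $B(0,r)$. We also use it in (\ref{F5}), with $F=\Phi-\langle\Phi\rangle$ and $r=\sqrt{1+t}$. In view of (\ref{D2}) the result is
\be \label{K5}
\|q_r\|_2\le C(\rho/r)^\theta, \qquad \|\chi\|_2\le C\rho^\theta\int_0^\infty e^{-\eta t}t^{-(1+\theta)/2}dt\le C\ell(\rho/\ell)^\theta.
\ee

Now let $u$ be a solution in $Q$ with $\|u\|_Q\le1$. After subtracting a constant we have $|u|_Q\le C\ell$. To see this, consider the spatial mean of $u$ with respect to a smooth bump supported in the interior of $\square$. By (\ref{A2}) it varies by at most $C\ell$ over $I$, and at each time the Poincar\'e inequality bounds the deviation of $u$ from it.

Put $\ve=(\rho/\ell)^{\theta/5}$ and $r=\sqrt{\rho\ell}$. Choose a cutoff $0\le\zeta\le1$ which vanishes at the ends of $I$ and within distance $2$ of the boundary of $\square$. We require that $\zeta=1$ except on a fraction $C\ve$ of $Q$, and that
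\[
|\na\zeta|\le C/(\ve\ell), \qquad |\na\na\zeta|+|\pa_t\zeta|\le C/(\ve\ell)^2.
\]
Write $\bar f(e)$ for the mean of $f$ over the ends of $e$, so that $\na(ff')=\bar f\,\na f'+\bar f'\,\na f$. Let $(\cdot,\cdot)$ be the inner product associated with $|\cdot|_Q$. We have $(a-\mu){\bf e}_j=q-a\na\chi$. Testing (\ref{E5}) with $\zeta u$, and (\ref{A2}) with $\zeta\chi$, gives
\begin{align*}
(q,\bar\zeta\na u)&=(\pa_t\chi-\eta\chi,\zeta u)-(q,\bar u\na\zeta),\\
(\bar\zeta\na\chi,a\na u)&=-(\zeta\chi,\pa_tu)-(\bar\chi\na\zeta,a\na u).
\end{align*}
We subtract and integrate by parts in time to obtain
\be \label{L5}
(\bar\zeta(a-\mu){\bf e}_j,\na u)=-((\pa_t\zeta+\eta\zeta)\chi,u)+(\bar\chi\na\zeta,a\na u)-(q,\bar u\na\zeta).
\ee

The left side of (\ref{L5}) differs from the $j$th component of $[(a-\mu)\na u]_Q$ by at most $C\sqrt\ve$. The first two terms on the right are at most $C\ve^{-2}\ell^{-1}|\chi|_Q$. The field $\Psi=\bar u\na\zeta$, extended by zero, satisfies $|\Psi|_Q\le C/\ve$ and $|\na\Psi|_Q\le C/(\ve^2\ell)$. Let $Q^+$ be $Q$ enlarged by $\ell$ in every spatial direction, with the same normalization of sums. Summing over $Q^+$, we have $(q,\Psi)=(q_r,\Psi)+(q,\Psi-\Psi_r)$ and $|\Psi-\Psi_r|_{Q^+}\le Cr|\na\Psi|_Q$. None of these bounds depends on $u$, whence
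\[
\E(Q,a,\mu)\le C\sqrt\ve+C\ve^{-2}\sum_{j=1}^2\Big[\ell^{-1}|\chi|_Q+|q_r|_Q+\frac r\ell\,|q|_{Q^+}\Big].
\]
By (\ref{K5}) and stationarity, the expectation of the right side is at most
\[
C\sqrt\ve+C\ve^{-2}(\rho/\ell)^{\theta/2}\le C(\rho/\ell)^{\theta/10}. \qedhere
\]
\end{proof}

\section{Langevin Environment}
It remains to pass from finite range environments to the environment $a_D$ of (\ref{E2}). For an integer $\rho\ge1$ put $\ve=\rho^{-\kappa/4}$. Let $V_\ve$ be the convolution of $V$ with a standard even mollifier supported in $[-\ve,\ve]$. Then $\la\le V_\ve''\le\La$, $|V_\ve'''|\le C/\ve$ and $|V'-V_\ve'|\le\La\ve$. Define
\be \label{A6}
a^\rho(t,e)=\frac12\sum_{x\in e}V_\ve''\big(\na\phi_{B(x,\rho)}(t,e)\big),
\ee
where the sum is over the two ends of $e$. Since $V$ and $V_\ve$ are even, the law of $a^\rho$ has the lattice symmetries. Thus $a^\rho$ has range $\rho+1$.

\begin{lem}
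If a block $Q$ of side $\ell$ lies at distance greater than $\rho$ from $D^c$, then
\be \label{B6}
\|d_Q(a_D,a^\rho)\|_*\le C\rho^{-\kappa/4}\sqrt{\log\ell}.
\ee
\end{lem}
\begin{proof}
Fix an edge $e$ of $Q$ and a time interval of length $2$, and let $X(t)=\na\phi_D(t,e)$. By (\ref{G1}) we have $dX=h\,dt+2\,d\tilde W$, where $\tilde W$ is a Brownian motion. By (\ref{I2}), the suprema of $|X|$ and $|h|$ over the interval have bounded sub-Gaussian norm. It\^o's formula for $U=V-V_\ve$ reads
\[
2\int_s^tU''(X)\,dt'=U(X(t))-U(X(s))-\int_s^tU'(X)h\,dt'-2\int_s^tU'(X)\,d\tilde W.
\]
Since $|U'|\le\La\ve$, the supremum over $s,t$ of the right side has sub-Gaussian norm at most $C\ve$. By (\ref{K2}), the supremum of $|V_\ve''(X(t))-a^\rho(t,e)|$ has sub-Gaussian norm at most $C\ve^{-1}\rho^{-\kappa/2}=C\ve$. We get (\ref{B6}) on taking the maximum over $O(\ell^4)$ edges and intervals.
\end{proof}

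From now on $\ell\ge2$ is a power of $2$ and $\rho=\lfloor\sqrt\ell\rfloor$, so that the right side of (\ref{B6}) is at most $C\ell^{-\al}$.

\begin{lem}
There exists $\ah\in[\la,\La]$, depending only on $V$, such that for every such $\ell$ and every block $Q$ of side $\ell$,
\be \label{C6}
\langle\E(Q,a^\rho,\ah)\rangle\le C\ell^{-\al}.
\ee
\end{lem}
\begin{proof}
Proposition 5.1 gives (\ref{C6}) with a constant $\mu_\ell$ in place of $\ah$. By (\ref{C5}) and (\ref{B6}), one then has $\langle\E(Q,a_D,\mu_\ell)\rangle\le C\ell^{-\al}$ whenever $Q$ is at distance greater than $\ell$ from $D^c$. Now let $Q$ have side $2\ell$, and take a sufficiently large square $D$ around it. By the last statement of Lemma 5.1, both $\E(Q,a_D,\mu_\ell)$ and $\E(Q,a_D,\mu_{2\ell})$ have expectation at most $C\ell^{-\al}$. So (\ref{D5}) gives $|\mu_\ell-\mu_{2\ell}|\le C\ell^{-\al}$. Hence $\mu_\ell$ has a limit $\ah$, and $|\mu_\ell-\ah|\le C\ell^{-\al}$.
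\end{proof}

\begin{proof}[Proof of Theorem 3.1]
We may assume that $T$ is large. Let $\del\in(0,1/2)$ be a constant to be fixed below. Choose $\ell\in[T^{1/12},2T^{1/12}]$, and choose $s\in[T^{1-\del},2T^{1-\del}]$ so that $T-s$ is a multiple of $\ell^2$. For $s\le t\le T$ put
\[
u(t,z)=G_{a_D}(t,z;0,y), \qquad v(t,z)=G_{\ah}(T+s,x;t,z).
\]
The equations satisfied by $u$ and $v$ imply that
\be \label{D6}
\sum_zv(T,z)u(T,z)-\sum_zv(s,z)u(s,z)=-\int_s^T\sum_e\na v\,(a_D-\ah)\na u\,dt.
\ee
By (\ref{B2}), $v(T,\cdot)$ and $u(s,\cdot)$ are probability distributions whose first moments about $x$ and $y$ respectively are at most $C\sqrt s$. From (\ref{B2})--(\ref{D2}) we also have
\[
|u(T,z)-u(T,x)|\le CT^{-1-\kappa/2}|z-x|^\kappa, \qquad |v(s,z)-v(s,y)|\le CT^{-3/2}|z-y|.
\]
Hence the left side of (\ref{D6}) differs from $G_{a_D}(T,x;0,y)-G_{\ah}(T,x;0,y)$ by at most $CT^{-1-\kappa\del/2}$.

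To estimate the right side, tile $[s,T]\times\Z^2$ by blocks $Q$ of side $\ell$. The energy identity, together with (\ref{A2}) and (\ref{B2}), gives
\[
\sum_Q\ell^4\|u\|_Q^2\le C\sum_zu(s,z)^2\le C/s.
\]
Let $z_Q$ be a spatial corner of $Q$, and put $k_Q=\exp[-c|z_Q-x|/\sqrt T]$ with $c$ small. By (\ref{D2}), on $Q$ the vector $\na v$ is bounded by $Cs^{-3/2}k_Q$, and its oscillation is at most $C\ell s^{-2}k_Q$. We replace $\na v$ by a constant vector on each block, and use (\ref{A5}) and the Schwarz inequality. Since $\E$ is bounded, the right side of (\ref{D6}) is at most
\be \label{E6}
\frac{CT}{s^2}\Big[\frac{\ell^2}{s}+\sum_Q\pi_Q\,\E(Q,a_D,\ah)\Big]^{1/2}, \qquad \pi_Q=\frac{\ell^4k_Q^2}{T^2},
\ee
in absolute value. Note that $\sum_Q\pi_Q\le C$ and $\ell^2/s\le CT^{-1/3}$.

We now bound the sum in (\ref{E6}). Since $N\ge T^{1/3}$, the blocks within distance $\ell$ of a mirror of $\Gamma_D$ have total weight at most $C\ell(N^{-1}+T^{-1/2})\le CT^{-1/4}$. Every other block $Q$ is carried by an element of $\Gamma_D$ to a block $Q'$ at distance greater than $\ell$ from $D^c$. The invariance of $a_D$ and (\ref{C5}) give
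\[
\sum_Q\pi_Q\,\E(Q,a_D,\ah)\le C\big[T^{-1/4}+S_1+S_2\big],
\]
where, with sums over these other blocks,
\[
S_1=\sum_Q\pi_Q\,d_{Q'}(a_D,a^\rho), \qquad S_2=\sum_Q\pi_Q\,\E(Q',a^\rho,\ah).
\]
Lemma 6.1 implies $\|S_1\|_*\le C\ell^{-\al}$, so $P(S_1>\ell^{-\al/2})\le C\exp[-c\ell^\al]$.

Lemma 6.2 implies $\langle S_2\rangle\le C\ell^{-\al}$. Furthermore $S_2$ is a function of the independent paths $W_z$, $z\in D$. A change of $W_z$ alters it by at most $c_z=C\sum\pi_Q$, the sum being over those $Q$ for which $Q'$ is within distance $\rho$ of $z$. Counting the images of $z$ under $\Gamma_D$, we find that
\[
\max_zc_z\le C\ell^2(N^{-1}+T^{-1/2})^2, \qquad \sum_zc_z\le C\ell^2.
\]
Thus $\sum_zc_z^2\le CT^{-1/3}$. The bounded differences inequality \cite{mc} states that $P(S_2>\langle S_2\rangle+h)\le\exp[-2h^2/\sum_zc_z^2]$. For $h=T^{-1/12}$ this probability is at most $\exp[-cT^{1/6}]$.

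We have shown that there is an $\al_1\in(0,1)$, independent of $\del$, such that the bracket in (\ref{E6}) is at most $CT^{-\al_1}$ outside an event of probability $C\exp[-T^{\al_1}]$. Outside that event,
\[
|G_{a_D}(T,x;0,y)-G_{\ah}(T,x;0,y)|\le CT^{-1}\big[T^{-\kappa\del/2}+T^{2\del-\al_1/2}\big].
\]
The inequality (\ref{A3}) follows on taking $\del=\al_1/8$.
\end{proof}

\end{document}
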